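\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}

\title{Cores of hypergraphs and $L$-systems without an exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a set of nonnegative integers. A hypergraph is an \emph{$L$-system} if the intersection of any two of its edges has size in $L$. Let $m(n,k,L)$ be the largest size of a $k$-uniform $L$-system on $n$ vertices. An old problem asks whether for all fixed $k$ and $L$ there is a real number $\alpha$ with $m(n,k,L)=\Theta(n^\alpha)$.

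We show that the answer is no. There are $k$ and $L$ for which $m(n,k,L)$ is $n^{34-o(1)}$ and also $o(n^{34})$.
\end{abstract}

\section{Definitions, $L$-systems and codes}

We write $[n]=\{1,\dots,n\}$ and identify a hypergraph with its set of edges. Logarithms and entropies are to base $2$.

\begin{definition}
Let $L\subseteq\{0,\dots,k-1\}$. A family $\cF\subseteq\binom{[n]}{k}$ is an {\bf $L$-system} if $|E\cap E'|\in L$ for all distinct $E,E'\in\cF$.
\end{definition}

\begin{definition}
Let $\cJ$ be a family of proper subsets of a finite set $U$. The {\bf agreement set} of two words of $[n]^U$ is the set of coordinates where they are equal. A set $\cC\subseteq[n]^U$ is a {\bf $\cJ$-code} if the agreement set of any two distinct words of $\cC$ belongs to $\cJ$. A {\bf base} of $\cJ$ is a subset of $U$ contained in no member of $\cJ$.
\end{definition}

For example, the words $(x,y,x+y)$ over $\mathbb Z_n$ form a code for the family of subsets of $[3]$ of size at most one, and every pair is a base of this family. A code is the same as a partite hypergraph with one part for each coordinate.

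\subsection{Two types of extremal numbers}

Let $m(n,k,L)$ be the largest size of an $L$-system in $\binom{[n]}k$, and let $M(n,\cJ)$ be the largest size of a $\cJ$-code in $[n]^U$. A base of size $r$ gives $M(n,\cJ)\le n^r$. If $w_t$ ($t\in U$) are positive integers, $k=\sum_t w_t$ and $L=\{\sum_{t\in X}w_t:X\in\cJ\}$, then
\begin{equation}\label{blow}
m(n,k,L)\ge M(\lfloor n/k\rfloor,\cJ).
\end{equation}
To see this, replace the possible entries in coordinate $t$ by disjoint sets of $w_t$ vertices.

The study of $m(n,k,L)$ for fixed $k,L$ and large $n$ began with Deza, Erd\H os and Frankl~\cite{DEF}. If $m(n,k,L)=\Theta(n^\alpha)$, then $\alpha$ is called the \emph{exponent} of $(k,L)$. Frankl~\cite{Fr} proved that every rational number $\alpha\ge1$ is an exponent. Frankl, Ota and Tokushige~\cite{FOT} found the exponents for $k\le12$, apart from essentially two cases. The following question underlies this line of work; see~\cite{FT,Tok}, and the survey~\cite{Kup} for background.

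\begin{problem}\label{prob}
Does every pair $(k,L)$ have an exponent?
\end{problem}

Much of the recent work concerns the value of the growth rate. Kupavskii and Terekhov~\cite{KT} study it through codes, closure systems and entropy. Shimizu and Tokushige~\cite{ST} treat the large Witt design, and F\"uredi's conjecture relating the exponent to the rank was disproved in~\cite{CF}. Problem~\ref{prob} asks about factors of size $n^{o(1)}$, which the growth rate does not detect.

Tur\'an problems without an exponent have been known since the $(6,3)$-theorem of Ruzsa and Szemer\'edi~\cite{RS}. There the forbidden configurations have three edges. In an $L$-system only pairs of edges are restricted.

\section{Main results, bounds for $m(n,k,L)$}

\subsection{The order of magnitude}

\begin{thm}\label{main}
There are $k$ and $L$ such that, as $n\to\infty$,
\[
n^{34-O(1/\log\log n)}\le m(n,k,L)\le O\big(n^{34}\,2^{-\sqrt{\log n}}\big).
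\]
In particular, $(k,L)$ has no exponent.
\end{thm}

The same bounds exclude every order of the form $n^\alpha(\log n)^\beta$. We do not determine the true order between them, and our $k$ is very large. We first obtain this behavior for codes.

\begin{thm}\label{code}
There is a family $\cJ_0$ with a base of size $30$ such that, for all large $n$,
\[
n^{30-O(1/\log\log n)}\le M(n,\cJ_0)\le n^{30}\,2^{-\sqrt{\log n}}.
\]
\end{thm}

\subsection{From codes to set systems}

An $L$-system sees only the sizes of the agreement sets, so \eqref{blow} can be far from sharp. After some padding it becomes sharp for codes that are close to the trivial bound.

\begin{thm}\label{transfer}
If $\cJ$ has a base of size $r$, then there are $k$ and $L$ such that
\[
\Omega\big(n^4M(\lfloor n/k\rfloor,\cJ)\big)\le m(n,k,L)\le O\big(n^4M(n,\cJ)+n^{r+7/2}\big).
\]
\end{thm}

Theorem~\ref{main} follows at once from Theorems~\ref{code} and~\ref{transfer}.

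Both upper bounds pass to a core resembling the one used by F\"uredi and Luo~\cite{FL} for traces. They delete the edges through $(r-1)$-sets of small degree, and account for the deleted edges by a selected subfamily. In the remaining \emph{$\alpha$-core} any vertex of an edge can be exchanged for many others, so configurations can be built one vertex at a time. We use one version of the core to pass from $L$-systems to codes, and a similar but stronger exchange property inside a dense code.

The family $\cJ_0$ records the identities of a Boolean ring with translations and a dilation. In the core of a dense $\cJ_0$-code these identities give an approximate rank function on operators. Each operator in a certain class can be named by $O(\log\log n)$ vertices, while the dilation produces more well-separated operators than there are names. Encoding algebra by dependencies goes back to von Staudt; for its use with entropy see K\"uhne and Yashfe~\cite{KY}. That finitely many relations can force all approximate solutions to be large is also the theme of Slofstra's work~\cite{Sl} on unitary matrices.

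\section{Constructions and proofs}

\subsection{Two constructions of codes}\label{sec:constr}

Until the end of Section~\ref{sec:upper}, put $r=30$ and $d=2^{35}$. For $\lambda\ge2$ and $\mu\ge1$ let $R$ be the ring of all functions from $[\mu]\times\mathbb Z_\lambda\times\mathbb Z_{2^\lambda}^d$ to $\mathbb F_2$. Represent $l\in\mathbb Z_\lambda$ by one of $0,\dots,\lambda-1$, and let $\beta_l(y)$ be the coefficient of $2^l$ in the binary expansion of $y$. For $i\in[d]$, with $e_i$ the $i$th unit vector, define
\begin{gather*}
(u_ix)(a,l,z)=x(a,l,z+2^le_i),\qquad (\sigma x)(a,l,z)=x(a,l-1,z),\\
(f_ix)(a,l,z)=\beta_l(z_i)\,x(a,l,z).
\end{gather*}
The maps $u_i^{\pm1},\sigma^{\pm1}$ are ring automorphisms, and $f_i$ is a multiplication. For $i\ne j$ we have
\begin{equation}\label{rel}
\begin{gathered}
u_iu_j=u_ju_i,\qquad f_if_j=f_jf_i,\qquad f_i^2=f_i,\\
u_if_i=(1+f_i)u_i,\qquad u_if_j=f_ju_i,\qquad u_i\sigma=\sigma u_i^2 .
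\end{gathered}
\end{equation}
The last relation holds on the set $R_0$ of functions vanishing for $l=\lambda-1$. The others hold on all of $R$.

Let $\Phi$ be the finite set of formulas in $x_1,\dots,x_r$ with at most ten operations, each being an addition, a multiplication, or one of $u_i^{\pm1},\sigma^{\pm1},f_i$. Let $\cC_{\lambda,\mu}\subseteq R^\Phi$ consist of the words $(\varphi(x))_{\varphi\in\Phi}$ with $x\in R_0^r$. Define $\cJ_0$ to be the family of all agreement sets of two distinct words in any of these codes. The variables $x_1,\dots,x_r$ form a base.

Take $\lambda=\lfloor(\log\log n)/2d\rfloor$ and the largest $\mu$ with $|R|\le n$. Then
\[
M(n,\cJ_0)\ge|R|^{r(1-1/\lambda)}\ge n^{r-O(1/\log\log n)},
\]
which is the lower bound in Theorem~\ref{code}. For the upper bound we only use the following consequence of the definition.
\begin{enumerate}
\item[(D)] Suppose that, for all $\lambda$ and $\mu$, the values of $\varphi_1,\dots,\varphi_t\in\Phi$ on $R_0^r$ determine the value of $\psi\in\Phi$. Then two words of a $\cJ_0$-code that agree at $\varphi_1,\dots,\varphi_t$ agree at $\psi$.
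\end{enumerate}

The second construction is the padding. Let $\cJ$ be a family on $U$ with $M(n,\cJ)\le n^s$ for all $n$. Take disjoint nonempty \emph{blocks} $B_i$ ($i\in U$) and a further set $G$ of two points. Let $\cJ^+$ consist of all sets of at most $s+1$ of these points that do not contain $G$, together with the sets $G\cup\bigcup_{i\in X}B_i$ for $X\in\cJ$.

\begin{lem}\label{pad}
$\Omega(n^2M(n,\cJ))\le M(n,\cJ^+)\le n^2M(n,\cJ)$.
\end{lem}

\begin{proof}
Fixing the entries on $G$ and keeping one point of each block turns a $\cJ^+$-code into a $\cJ$-code. This gives the upper bound.

Let $\cC$ be a largest $\cJ$-code. Choose independent random permutations $\pi_{t,g}$ of $[n]$ for all block points $t$ and all $g\in[n]^2$. For $g\in[n]^2$ and $c\in\cC$ form the word with entries $g$ on $G$ and $\pi_{t,g}(c_i)$ at $t\in B_i$. Two words with the same $g$ have agreement set in $\cJ^+$. If their $g$'s differ in $j\in\{1,2\}$ places, this fails only when they agree at $s+j$ block points, which has probability $O(n^{-s-j})$. Each word has at most $2n^{s+j}$ such partners. So for some choice the graph of failing pairs has bounded average degree, and a largest independent set is the required code.
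\end{proof}

\subsection{Two cores of a hypergraph}

The first lemma is a weak form of F\"uredi's intersection semilattice theorem~\cite{Fu}. We prove it by the deletion and selection procedure of~\cite{FL}.

\begin{lem}\label{core1}
For every $L$-system $\cF\subseteq\binom{[n]}k$ there are an intersection-closed family $\cM$ of subsets of $[k]$ with sizes in $L$, and an $\cM$-code in $[n]^k$ of size $\Omega_k(|\cF|)$.
\end{lem}

\begin{proof}
Pass to a $k$-partite subfamily $\cG$ of size at least $k!|\cF|/k^k$, and let $\cI$ be its family of agreement sets. For an edge $E$ let $E[I]$ be its trace on the parts indexed by $I$. Start with $\cA=\cG$ and repeat the following step as long as possible. Suppose that $E\in\cA$, $I\in\cI$, and that some set of at most $k$ vertices outside $E[I]$ meets every edge of $\cA$ containing $E[I]$. Delete all these edges from $\cA$. At least a $1/k$ fraction of them share a vertex outside $E[I]$; put those into $\cB_I$.

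Suppose that an edge $E_0$ survives, and let $I_1,\dots,I_t\in\cI$. We can successively choose $E_j\in\cA$ containing $E_{j-1}[I_j]$ and avoiding $E_0\setminus E_{j-1}[I_j]$. Then $E_t\cap E_0=E_0[I_1\cap\dots\cap I_t]$, so $|I_1\cap\dots\cap I_t|\in L$. Thus the intersection closure of $\cI$ serves as $\cM$, and $\cG$ as the code.

Otherwise some $\cB_I$ has at least $|\cG|/(k2^k)$ edges. Two of them that agree on $I$ were deleted in the same step, so they share a further vertex. Hence $I$ is not an agreement set of $\cB_I$. Replace $\cG$ by $\cB_I$ and start again. This happens at most $2^k$ times.
\end{proof}

In the second core, one vertex can be exchanged in several edges at once. For $E\in[n]^r$ let $E[c\to z]$ be the word obtained by changing entry $c$ to $z$. Call a nonempty $\cA\subseteq[n]^r$ a {\bf $K$-fold core} if for every $c\in[r]$ and all $E_1,\dots,E_K\in\cA$ there are at least $n^{1-1/K}$ values $z$ with $E_j[c\to z]\in\cA$ for all $j$. We find it by repeated dependent random choice, as in~\cite{FS,FSSTZ}.

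\begin{lem}\label{core2}
Let $n$ be large, $H=\log n$ and $K=\lfloor H^{2^{-33}}\rfloor$. Every $\cG\subseteq[n]^r$ of density at least $2^{-\sqrt H}$ contains a $K$-fold core.
\end{lem}

\begin{proof}
Put $s_r=K$, $t_c=K(rs_c+1)$ and $s_{c-1}=s_c(t_c+1)$ for $c=r,\dots,1$. Since $2rKs_{c-1}\le(2rKs_c)^2$, we have $s_0=O(H^{1/4})$.

Let $\cG_0=\cG$. Given $\cG_{c-1}$, of density $\rho$, choose a random sequence $T_c$ of $t_c$ elements of $[n]$ and put
\[
\cG_c=\{E\in\cG_{c-1}:E[c\to z]\in\cG_{c-1}\text{ for all }z\in T_c\}.
\]
By convexity its expected density is at least $\rho^{t_c+1}$. Call a list of $s_c$ words bad if it has fewer than $n^{1-1/K}$ common replacements at $c$ within $\cG_{c-1}$. The probability that $\cG_c$ contains a bad list is at most $n^{rs_c}n^{-t_c/K}=1/n$. So if $\rho^{t_c+1}\ge2/n$, we can choose $\cG_c$ with no bad list and with density at least $\rho^{t_c+1}/2$. By induction these densities are at least $2^{-s_0(\sqrt H+1)}$, so the condition holds at every step. Note that a replacement at $c$ of a word of $\cG_c$ lies in $\cG_c$ whenever it lies in $\cG_{c-1}$.

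A word lies in $\cG_r$ exactly when $\cG_c$ contains all words obtained from it by keeping each entry $c'>c$ or changing it to a member of $T_{c'}$. For $K$ words of $\cG_r$ this gives at most $s_c$ words of $\cG_c$. Their common replacements at $c$ show that $\cG_r$ is a $K$-fold core.
\end{proof}

\subsection{A rank function on the core}

Suppose that $n$ is large and that a $\cJ_0$-code has more than $n^r2^{-\sqrt H}$ words, where $H=\log n$. Identify each word with its entries at $x_1,\dots,x_r$, and let $\cA$ be the $K$-fold core given by Lemma~\ref{core2}. We derive a contradiction in this subsection and the next.

An object is \emph{short} if its size is at most $(\log H)^C$, and $\delta$ denotes a quantity at most $(\log H)^C/K$. The constant $C$ may grow from one statement to the next, but does not depend on $n$. All states, terms and derivations below are short.

\paragraph{States.}
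A \emph{symbol} of \emph{color} $c\in[r]$ is an entry occurring at $x_c$ in some word of $\cA$. A \emph{face} is a set of symbols occurring together in a word of $\cA$. We write formulas directly on faces. For example, if $\{a,b,c\}$ is a face with colors $i,j,l$, then the \emph{value} of $a+bc$ is the entry at $x_i+x_jx_l$ of a word containing this face. By (D), it does not depend on the word.

A \emph{state} consists of jointly distributed random symbols, called \emph{wires}, each of a fixed color, and some formulas on them, called \emph{equations}. The wires of an equation must form a face in every outcome. We write $h$ for entropy conditional on the values of all equations, divided by $H$. Thus every wire and every value has $h\le1$. A wire with only one value is a \emph{constant}. A formula on wires that always form a face is \emph{fixed} if its value is determined by the values of the equations. By (D):
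\begin{enumerate}
\item[($*$)] If $\varphi_1,\dots,\varphi_t,\psi$ lie on one face, the $\varphi_i$ are fixed, and they determine $\psi$ on $R_0^r$, then $\psi$ is fixed.
\end{enumerate}

We may add constants to a state, condition it on an event, or take the union of two independent states. We may also add a \emph{new wire} of any color $c$, as follows. In each outcome the present wires form fewer than $K$ faces. Since $\cA$ is a $K$-fold core, at least $n^{1-1/K}$ symbols of color $c$ extend all those faces that do not use color $c$. The new wire is uniform among these symbols. Consequently, new wires of distinct colors form a face together with any old face that avoids their colors.

A \emph{gate} $v=\psi$ is a new wire $v$ together with the equation $v+\psi$, where $\psi$ is a formula on an old face. Given the old wires, $v$ and the value of $v+\psi$ determine each other. So this value has entropy at least $(1-1/K)H$ given the old wires. Hence \emph{a gate changes every conditional entropy $h$ of old wires by at most $1/K$}.

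\paragraph{Terms and derivations.}
The \emph{letters} are $u_i^{\pm1},\sigma^{\pm1},f_i$, and one letter $m_a$ for each symbol $a$. We read $m_av$ as the product of $v$ with the constant $a$. \emph{Terms} are built from $1$ and the letters by sums and products. \emph{Expressions} are built from wires by sums and by applying letters. A term acts on an expression by $(p+q)x=px+qx$ and $(pq)x=p(qx)$.

A \emph{linear equation} of a state is a fixed formula that is a sum of at most four summands, each a wire or a letter applied to a wire. We read it as the statement that this sum is zero. An identity between expressions is \emph{derivable} if it has a short equational proof from the linear equations, the laws of an $\mathbb F_2$-vector space, the additivity of the letters, and the following relations.
\begin{enumerate}
\item[(i)] The relations \eqref{rel}, and $gg^{-1}=1$ for $g\in\{u_i^{\pm1},\sigma^{\pm1}\}$.
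\item[(ii)] $m_a^2=m_a$ and $m_af_i=f_im_a$. Also $m_am_b=m_bm_a$ if $\{a,b\}$ is a face.
\item[(iii)] To a formula $\varphi$ of the form $a+b$, $a+b+c$ or $a+gb$ on a face, associate the term $m_a+m_b$, $m_a+m_b+m_c$ or $m_a+m_b^*$, respectively. Here $m_b^*=gm_bg^{-1}$ if $g\in\{u_i^{\pm1},\sigma^{\pm1}\}$, and $m_b^*=gm_b$ for the other letters. If the same formula has the same value on two faces, then the two associated terms are equal.
\end{enumerate}
In the ring, the term in (iii) is multiplication by $\varphi$.

A \emph{bundle} is a set of $r$ wires, one of each color, whose pairwise sums are fixed. To \emph{evaluate} a list of expressions in a state, first add all constants that are needed. Then add a bundle for every old wire and every subexpression, in order. Its first wire is a gate that copies the old wire, or applies a letter or an addition to wires of earlier bundles. Its other wires are gates copying the first. Evaluation changes the entropies of old wires by at most $\delta$. In particular, we can always add a wire that is derivably equal to a given expression.

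For a term $p$, a \emph{$p$-state} consists of the constants of $p$ and one bundle for each subexpression of $px$. Any of its wires with distinct colors, at most one of them among these constants, must form a face. Its equations are the sums within bundles and the formulas defining each subexpression from its immediate parts, for all choices of wires with distinct colors. Otherwise the distribution is arbitrary. Define
\[
\|p\|=\sup h(y),
\]
where the supremum is over all $p$-states and $y$ is a wire in the bundle of $px$.

\begin{lem}\label{sound}
If $y=\sum_ip_ix_i+\sum_jq_jv_j$ is derivable in a state, where $y,x_i,v_j$ are wires, then $h(y\mid v_1,v_2,\dots)\le\sum_i\|p_i\|+\delta$.
\end{lem}

\begin{proof}
Evaluate all expressions in the derivation. Say that a linear formula on bundles \emph{holds} if it is fixed for some choice of their wires whose colors are distinct and avoid the colors of its constants. By ($*$) we may change the chosen wires one at a time, so it is then fixed for every such choice. In the same way, each linear equation of the old state holds for the corresponding bundles.

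We claim that for every identity in the derivation, the sum of the bundles of its two sides holds. A step other than (iii) involves at most $15$ bundles and constants, and its constants form a face. So we can represent all of them on a single face. On $R_0^r$ the formula of the conclusion is a function of the constants and the formulas of the premises, so ($*$) applies. For instance, the additivity of $m_a$ comes from
\[
t+y''=(t+y+y')+(y+ax)+(y'+ax')+(y''+as)+a(s+x+x').
\]
The last relation of \eqref{rel} is valid in such a step because it is applied to a variable, and the variables range over $R_0$.

For (iii), let $y'$ and $y''$ be the bundles of the two associated terms applied to $x$. By ($*$), the formula $y'+\varphi x$ is fixed when $\varphi$ is taken on the first face. On $R_0^r$ this formula is determined by $\varphi$, $x$ and $y'$. By (D) it therefore has the same value on the second face. Now ($*$) on the second face shows that $y'+y''$ holds. This proves the claim.

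It follows that $y$ is determined by the equations, the $v_j$ and the bundles of the $p_ix_i$. The bundles inside $p_ix_i$ form a $p_i$-state whose equations are fixed, so the last of them has $h\le\|p_i\|$.
\end{proof}

For terms, write $p\approx q$ if $\|p+q\|\le\delta$. For numbers, $\approx$ means equality up to $\delta$.

\begin{lem}\label{norm}
The function $\|\cdot\|$ has the following properties.
\begin{enumerate}
\item[{\rm(a)}] $\|p+q\|\le\|p\|+\|q\|$, $\|pq\|\le\min\{\|p\|,\|q\|\}$, and $\|1\|\approx1$.
\item[{\rm(b)}] If $px=qx$ is derivable without linear equations, then $\|p\|\approx\|q\|$ and $p\approx q$.
\item[{\rm(c)}] If $y=px$ is derivable in a state, then $h(y)\ge\|p\|-(1-h(x))-\delta$.
\item[{\rm(d)}] If $e^2\approx e$ and $ep\approx pe$, then $\|p\|\approx\|ep\|+\|(1+e)p\|$.
\end{enumerate}
\end{lem}

\begin{proof}
A $(p+q)$-state or a $pq$-state contains a $p$-state and a $q$-state, and in each of them the input determines the output. This gives the two inequalities in (a). A new wire gives $\|1\|\approx1$. For (b), apply Lemma~\ref{sound} in a $p$-state, a $q$-state and a $(p+q)$-state. By (a) and (b), we may add and multiply the relations $\approx$, and $p\approx q$ implies $\|p\|\approx\|q\|$.

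For (c), take the union with an independent $p$-state with input $x'$, output $y'$ and $h(y')\approx\|p\|$. Add a wire $x''=x+x'$. Then $h(x''\mid x')\ge h(x)-\delta$, so the mutual information of $x''$ and $y'$ is at most $1-h(x)+\delta$. Since $y'=y+px''$ is derivable, $h(y'\mid x'')\le h(y)+\delta$. Adding these two bounds gives (c).

For (d), one inequality follows from (a) and (b). For the other, take independent states with $y=epx$ and $y'=(1+e)px'$ such that $h(y,y')\approx\|ep\|+\|(1+e)p\|$. Add a wire $t=p(ex+(1+e)x')$. Then
\[
y=et+ep(1+e)(x+x'),\qquad y'=(1+e)t+(1+e)pe(x+x')
\]
are derivable, and $ep(1+e)\approx(1+e)pe\approx0$. By Lemma~\ref{sound}, $h(y,y')\le h(t)+\delta\le\|p\|+\delta$.
\end{proof}

\subsection{Proof of the upper bound for codes}\label{sec:upper}

A \emph{fiber} is a state conditioned on the values of its equations. Given two outcomes $\alpha,\beta$ of a fiber, put $\Delta_v=m_{\alpha(v)}+m_{\beta(v)}$ for each wire $v$. By (iii), linear equations of the state give relations between these terms:
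\begin{equation}\label{diff}
\begin{array}{lcll}
v=v' &\Rightarrow& \Delta_v\approx\Delta_{v'},\\
v=v'+v'' &\Rightarrow& \Delta_v\approx\Delta_{v'}+\Delta_{v''},\\
v=gv' &\Rightarrow& \Delta_v\approx g\Delta_{v'}g^{-1} &\text{if } g\in\{u_i^{\pm1},\sigma^{\pm1}\},\\
v=gv' &\Rightarrow& \Delta_v\approx g\Delta_{v'} &\text{if $g$ is $f_i$ or $m_a$.}
\end{array}
\end{equation}
The next lemma uses the law $x^2=x$ to show that these differences can have large rank.

\begin{lem}\label{large}
Let $p$ be a term and $Z$ a set of at least $n^{1-\delta}$ symbols of one color. Then some $a,b\in Z$ satisfy $\|p(m_a+m_b)\|\ge\|p\|/4-\delta$.
\end{lem}

\begin{proof}
Let $\rho$ be the maximum of $\|p(m_a+m_b)\|$ over $a,b\in Z$. Start with three independent wires uniform on $Z$, and copy them by gates to wires $z_1,z_2,z_3$ of distinct colors. Add the equation $\xi=z_1+z_2+z_3$. Then $h(z_1,z_2,z_3)\ge2-\delta$, and we pass to a fiber in which this still holds. Any two of the $z_j$ determine the third. So $h(z_1)\ge1-\delta$, and the mutual information of $z_1$ and $z_j$ is at most $\delta$ for $j=2,3$.

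Let $a_1,a_2,a_3$ be the values of $z_1,z_2,z_3$ in one outcome. Add them as constants and put $A_j=m_{a_j}$. By \eqref{diff},
\begin{equation}\label{small}
\|p(m_b+A_j)\|\le\rho+\delta\qquad\text{for every value $b$ of $z_j$.}
\end{equation}
Add gates $y_2=z_1z_2$, $y_3=z_1z_3$, $z=z_1$ and $t=\xi z$ in four further colors. Since $z_1^2=z_1$ in the ring, we have there
\[
y_2+y_3+t+z_1=(y_2+z_1z_2)+(y_3+z_1z_3)+(t+\xi z)+\xi(z+z_1).
\]
So $y_2+y_3+t+z_1$ is a linear equation by ($*$). The formula $t+\xi z$ is determined by $\xi,t,z$, and $\xi$ has the same value on $\{a_1,a_2,a_3\}$ as on $\{z_1,z_2,z_3\}$. By (D), $t+A_1z+A_2z+A_3z$ is a linear equation too. Add wires
\[
w_j=p(y_j+A_1z_j+A_jz_1)\qquad(j=2,3).
\]
From these two linear equations, $z=z_1$ and $z_2+z_3=z_1$, we derive $w_2+w_3=pz_1$. By Lemmas~\ref{sound} and~\ref{norm}(c),
\[
\|p\|\le h(w_2)+h(w_3)+\delta .
\]

Now condition on $z_1=b$. The gate defining $y_j$ becomes the linear equation $y_j=m_bz_j$, so $w_j=p(m_b+A_1)z_j+pA_jz_1$ is derivable. Lemma~\ref{sound} and \eqref{small}, averaged over $b$, give $h(w_j\mid z_1)\le\rho+\delta$. Symmetrically, $h(w_j\mid z_j)\le\rho+\delta$. The entropy of $w_j$ is at most the sum of these two quantities and the mutual information of $z_1$ and $z_j$. Hence $h(w_j)\le2\rho+\delta$, and $\|p\|\le4\rho+\delta$.
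\end{proof}

A \emph{name} is a short sum of letters $m_a$. Put $T=\lceil\log H\rceil$, and let $\cN$ be the set of names with exactly $2T$ summands. Then
\begin{equation}\label{few}
|\cN|\le(rn)^{2T}=2^{O(H\log H)} .
\end{equation}

\begin{lem}\label{names}
{\rm(a)} Any names $p,q$ satisfy $pq\approx qp$ and $p^2\approx p$.

{\rm(b)} Let $P$ be one of $1$, $p$, $f_ip$, $gpg^{-1}$, where $p$ is a name and $g\in\{u_i^{\pm1},\sigma^{\pm1}\}$. Then $P\approx q$ for some $q\in\cN$.
\end{lem}

\begin{proof}
For (a), by (ii) it suffices to show that $m_am_b\approx m_bm_a$ for all symbols $a,b$. Start with the constants $a,b$. Add a new wire $x$ and a gate $v=m_bx$, in colors other than those of $a$ and $b$. Pass to a fiber in which $x$ takes at least $n^{1-\delta}$ values. For any two outcomes, $\Delta_v\approx m_b\Delta_x$ by \eqref{diff}. Also $m_a$ commutes with $\Delta_x$ and $\Delta_v$ by (ii). Hence
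\[
(m_am_b+m_bm_a)\Delta_x\approx m_a\Delta_v+\Delta_vm_a\approx0,
\]
and Lemma~\ref{large} gives $m_am_b+m_bm_a\approx0$.

For (b), we construct terms $P_t$, each equal to $P$ plus a name with $2t$ summands, starting from $P_0=P$. Evaluate $P_tx$ for a new wire $x$, and let $y$ be a wire of the last bundle. Pass to a fiber in which $x$ takes at least $n^{1-\delta}$ values. Applying \eqref{diff} and (a) along the evaluation, we get for any two outcomes
\[
\Delta_y\approx P_t\Delta_x\approx\Delta_xP_t .
\]
For example, for the summand $gpg^{-1}$ the intermediate wire $v=g^{-1}x$ has $\Delta_v\approx g^{-1}\Delta_xg$, and $\Delta_v$ commutes with $p$ by (a). By Lemma~\ref{large} we can choose the outcomes so that $\|P_t\Delta_x\|\ge\|P_t\|/4-\delta$. Put $P_{t+1}=P_t+\Delta_y\approx(1+\Delta_x)P_t$. Lemma~\ref{norm}(d), with $e=\Delta_x$, gives $\|P_{t+1}\|\le\frac34\|P_t\|+\delta$. As $(3/4)^T\le1/K$, we obtain $P_T\approx0$.
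\end{proof}

\begin{proof}[Proof of Theorem~\ref{code}]
It remains to contradict \eqref{few}. Write $p^g=gpg^{-1}$. Conjugation by a bounded word in $u_i^{\pm1},\sigma^{\pm1}$ changes $\|p\|$ by at most $\delta$. For $\pi,\tau\in\{0,1\}^d$ put
\[
F_\pi=\prod_i(f_i+\pi_i),\qquad u^\tau=\prod_iu_i^{\tau_i}.
\]
By \eqref{rel}, the $F_\pi$ are orthogonal idempotents with sum $1$. They commute with each $u_i^2$, and conjugation by $u^\tau$ or its inverse takes $F_\pi$ to $F_{\pi+\tau}$, with addition modulo $2$.

Every term $q$ below whose norm we split arises from members of $\cN$ by boundedly many sums, conjugations and multiplications by the $f_i$. By Lemma~\ref{names}(b) it is within $\delta$ of a member of $\cN$. So it commutes with the $f_i$ up to $\delta$, and Lemma~\ref{norm}(d) gives
\begin{equation}\label{split}
\|q\|\approx\sum_\pi\|F_\pi q\| .
\end{equation}
These errors are bounded uniformly over all members of $\cN$.

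For $p\in\cN$ let $\iota(p)=\sum_i\|p^{u_i}+p\|$. Then $\|p^{u^\tau}+p\|\le\iota(p)+\delta$ and $\sum_i\|p^{u_i^2}+p\|\le2\iota(p)+\delta$. By \eqref{split}, for each $\pi$ there is a $\tau$ with
\[
\sum_i\big\|F_{\pi+\tau}(p^{u_i^2}+p)\big\|\le2^{1-d}\iota(p)+\delta .
\]
Fix such a $\tau$ and put $p[\pi]=F_\pi\,p^{u^\tau}$. Conjugating the last inequality by $u^\tau$ gives
\begin{equation}\label{junk}
\sum_i\big\|p[\pi]^{u_i^2}+p[\pi]\big\|\le2^{1-d}\iota(p)+\delta .
\end{equation}
To each list $(p_\pi)$ of $2^d$ members of $\cN$ assign a member $P\in\cN$ with
\[
P\approx\Big(\sum_\pi p_\pi[\pi]\Big)^{\sigma}.
\]
Let $P'$ be assigned to a second list $(p'_\pi)$, and suppose that all members of both lists have $\iota\le\eta$. The relation $u_i\sigma=\sigma u_i^2$ and \eqref{junk} give
\begin{equation}\label{step1}
\iota(P)\le2\eta+\delta .
\end{equation}
For $q=p_\pi+p'_\pi$, each $\|F_{\pi+\tau}q\|$ is at most $\|F_\pi q\|+2\eta+\delta$. So \eqref{split} gives $\|F_\pi q\|\ge2^{-d}\|q\|-2\eta-\delta$. Also $\|p_\pi[\pi]+p'_\pi[\pi]\|\ge\|F_\pi q\|-2\eta-\delta$. Using \eqref{split} once more,
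\begin{equation}\label{step2}
\|P+P'\|\ge2^{-d}\sum_\pi\|p_\pi+p'_\pi\|-2^{d+2}\eta-\delta .
\end{equation}

Choose $p_0,p_1\in\cN$ with $p_0\approx0$ and $p_1\approx1$. From now on fix one value of $\delta$ that is valid in \eqref{step1} and \eqref{step2} for all lists, and for which $\iota(p_0),\iota(p_1)\le\delta$ and $\|p_0+p_1\|\ge1-\delta$. Iterating the assignment $l$ times gives a member $p_\theta\in\cN$ for every binary word $\theta$ of length $N=2^{dl}$. By induction on $l$,
\[
\iota(p_\theta)\le(2^{l+1}-1)\delta,\qquad
\|p_\theta+p_{\theta'}\|\ge\frac{{\rm dist}(\theta,\theta')}{N}-O(2^l\delta),
\]
where dist is the Hamming distance.

Take the least $l$ with $N\ge H^2$. Then $2^l\le2H^{2^{-34}}$, so $2^l\delta=o(1)$. A greedy choice gives $2^{N/10}$ words with pairwise distances at least $N/4$. Their names are distinct, because $p+p\approx0$ for every name $p$. Thus $|\cN|\ge2^{H^2/10}$, contrary to \eqref{few}.
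\end{proof}

\subsection{Proof of the bounds for $L$-systems}

We now prove Theorem~\ref{transfer}, so $r$ is arbitrary. Fix a prime $p>r+4$. Let $\cJ_1=\cJ^+$, formed with $s=r$, blocks of size $1$ on the base, and blocks of size $p$ elsewhere. Let $\cJ_2=\cJ_1^+$, formed with $s=r+2$ and all blocks of size $b=p+1$. The ground set of $\cJ_j$ has size congruent to $r+2j$ modulo $p$. Moreover, for $j=1,2$ and $i=0,1,2$,
\begin{equation}\label{res}
X\in\cJ_j,\ |X|\ge i\quad\Longrightarrow\quad |X|\bmod p\in\{i,\dots,r+2j-1\}.
\end{equation}

Label the ground set of $\cJ_2$ by $[Q]$ so that $G=\{Q-1,Q\}$ and all blocks $B_j$ have the same sum of labels, say $S$. This is possible because $b$ is even: keep $t$ and $Q-1-t$ in the same block. Put $\Lambda=Qp2^Q$ and $W=\Lambda^{Q+1}$. For $t\in[Q]$ choose an integer $w_t$ with
\[
0\le w_t-W-\Lambda^t<p2^Q,\qquad w_t\equiv1\pmod p,\qquad w_t\equiv2^{Q-t}\pmod{2^Q}.
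\]
Then $W<w_1<\dots<w_Q<2W$. Let $k=\sum_tw_t$ and $L=\{\sum_{t\in X}w_t:X\in\cJ_2\}$. Expansion in base $\Lambda$ and divisibility by powers of $2$ give two further properties.
\begin{enumerate}
\item[(W1)] If a sum of weights, with repetitions allowed, is at most $k$, then it determines its summands. Their number is the integer part of the sum divided by $W$.
\item[(W2)] The weight $w_t$ is not an integer combination of $w_1,\dots,w_{t-1}$.
\end{enumerate}
The lower bound in Theorem~\ref{transfer} follows from \eqref{blow} and Lemma~\ref{pad}.

For the upper bound, let $\cM$ and the code $\cC$ be given by Lemma~\ref{core1}. We may assume that $|\cC|>n^{r+7/2}$. Call $[k]$ and the members of $\cM$ \emph{closed}. The \emph{closure} of a set is the least closed set containing it. For $A\subseteq[k]$, let $h(A)$ now be the entropy of the restriction to $A$ of a uniformly random word of $\cC$, divided by $\log n$. Taking the closure does not change $h$, single points have $h\le1$, and $h([k])>r+7/2$.

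The following is a form of the polynomial argument of Frankl and Wilson~\cite{FW}.

\begin{lem}\label{poly}
If the sizes of the proper closed sets containing $A$ lie in $j$ residue classes modulo $p$, none of which contains $k$, then $h([k])\le h(A)+j$.
\end{lem}

\begin{proof}
It suffices to find $j$ points which together with $A$ have closure $[k]$. If there are none, then for each $i\le j$ every $i$-tuple of points lies in a proper closed set containing $A$. Inclusion--exclusion gives $k^i=\sum_Dc_D|D|^i$, where $D$ runs over these sets and the integers $c_D$ do not depend on $i$. This is impossible, since some polynomial of degree $j$ vanishes modulo $p$ at every $|D|$ but not at $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
By (W1), each closed set $A$ has a unique \emph{type} $\tau(A)\in\cJ_2\cup\{[Q]\}$ of weight $|A|$. Its \emph{level} $|\tau(A)|$ is monotone in $A$ and congruent to $|A|$ modulo $p$. By \eqref{res} and Lemma~\ref{poly}, a closed set of level at least $1$ has $h>1/2$, and one of level at least $2$ has $h>3/2$. So the closure of each point has level $1$.

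If a closed set has size $w_t$, then by (W2) and inclusion--exclusion its proper closed subsets do not cover it. So it is the closure of a point, and has $h\le1$. If two sets of level $1$ intersect, their union has $h<1+1-1/2$ by submodularity, so its closure has level $1$. Hence the maximal sets of level $1$ partition $[k]$. By (W1) they can be listed as $C_1,\dots,C_Q$ with $|C_t|=w_t$.

For closed $A$ let $P(A)=\{t:A\cap C_t\ne\emptyset\}$. For $t\in P(A)$ we have $|A\cap C_t|=w_{s(t)}$ with $s(t)\le t$. By (W1), the map $s$ is a bijection from $P(A)$ to $\tau(A)$. Each such intersection is more than half of $C_t$, so $P(A\cap A')=P(A)\cap P(A')$ for closed $A,A'$.

Put $\Gamma=C_{Q-1}\cup C_Q$. A closed set $A\supseteq\Gamma$ has $G\subseteq\tau(A)$. Therefore $\tau(A)=G\cup\bigcup_{j\in X(A)}B_j$, where $X(A)\in\cJ_1$ unless $A=[k]$. If $|X(A)|\ge i$ with $i\in\{1,2\}$, then \eqref{res} for $\cJ_1$ and Lemma~\ref{poly} give $h(A)>i+3/2$. Now $h(\Gamma)\le2$ and $h(\Gamma\cup C_t)\le3$. So $\Gamma$ is closed, and for $t\le Q-2$ the closure $D_t$ of $\Gamma\cup C_t$ has $|X(D_t)|=1$.

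The set $Y_t=P(D_t)\setminus G$ contains $t$ and has $b$ elements. If $A\supseteq\Gamma$ is closed, then $A\cap D_t$ has level $2$ or $2+b$, so $P(A)$ either contains $Y_t$ or is disjoint from it. Thus the distinct sets $Y_t$ partition $[Q-2]$, and $P(A)\setminus G$ is a union of some of them.

Since $s(t)\le t$, the labels in each $Y_t$ have sum at least $S$. The blocks also partition $[Q-2]$, and each has sum $S$. So every $Y_t$ has sum exactly $S$. It follows that for closed $A\supseteq\Gamma$ the sets $P(A)$ and $\tau(A)$ have equal sums. This forces $s(t)=t$ for all $t\in P(A)$, that is,
\[
A=\bigcup_{t\in\tau(A)}C_t .
\]

The words of $\cC$ have at most $n^2$ restrictions to $\Gamma$, because $\Gamma$ is the closure of two points. Fix one restriction. For each block $B_j$ keep one point of one set $C_t$ with $t\in B_j$. By the last display, the words with this restriction project injectively onto a $\cJ_1$-code. Therefore $|\cC|\le n^2M(n,\cJ_1)\le n^4M(n,\cJ)$, by Lemma~\ref{pad}.
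\end{proof}

\end{document}
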